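\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{On the Universality of a Single Non-Gaussian Gate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
I show that the Gaussian unitaries on $L^2(\R^n)$, together with any one
non-Gaussian unitary of finite energy, generate a dense subgroup of the
unitary group. When the energy grows polynomially, so does the cost of
approximation. This proves the universality principle of Lloyd and
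Braunstein for all such gates. If measurements are allowed, no condition on
the energy is needed.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

A quantum computer with continuous variables acts on $n$ oscillators, or
``modes,'' by unitary operators on $L^2(\R^n)$, or ``gates.'' The simplest
gates are the Gaussian ones, which are generated by Hamiltonians of degree at
most two in the positions and momenta. They form a finite-dimensional Lie
group $\cG$, so something must be added to them.

In 1999 Lloyd and Braunstein argued that one more Hamiltonian is enough
\cite{lb}. Their reason was that the quadratic polynomials and any polynomial
of higher degree generate all polynomials under commutators. The conclusion
has become the standard criterion for universality in the subject, and is
commonly quoted in the following form.

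\begin{quote}
{\em The Gaussian gates and any one non-Gaussian gate suffice to approximate
every unitary operator.}
\end{quote}

The argument is formal, however. The polynomials it produces need not be
essentially self-adjoint, so the product formulas which are to turn
commutators into gates are not justified, and they come with no error bounds;
see \cite{wtl,abc} for discussions. Nor does it apply to a gate which is given
in isolation, or whose generator is not a polynomial.

Finite-dimensional analogues are known. Nebe, Rains and Sloane proved one for
the Clifford group of a system of qubits \cite{nrs}, and Oszmaniec and
Zimbor\'as classified the extensions of linear optics at fixed particle number
\cite{oz}. In infinite dimensions there are results for particular
nonlinearities: Hamiltonians whose point spectrum satisfies a nonresonance
condition \cite{bccs,ke}, and the family of all phase gates in the number
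basis \cite{kr}. More recently Arzani, Booth and Chabaud showed that general
gates can be approximated by flows of polynomial Hamiltonians whose degree
increases with the energy and the accuracy \cite{abc}. As far as I know, the
principle itself has not been proved. Neither has its quantitative
counterpart, that the power of a bosonic computer does not depend on which
non-Gaussian gate it is given (cf.\ \cite{cjmm}).

Some terminology is needed to say what I prove. Write
$R=(Q_1,\dots,Q_n,P_1,\dots,P_n)$ for the positions and momenta, and set
\[
a_j=(Q_j+iP_j)/\sqrt2,\qquad N_j=a_j^*a_j,\qquad N=N_1+\dots+N_n .
\]
The Hermite functions $e_\alpha$, $\alpha\in\mathbb N^n$, are the joint
eigenvectors of the $N_j$.

\begin{defn}
A gate $U$ has {\sl finite energy} if $\|N^{1/2}Ue_\alpha\|<\infty$ for every
$\alpha$. It has {\sl polynomial energy} if these numbers are bounded by a
polynomial in $|\alpha|$.
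\end{defn}

The first condition asks only that a state with finitely many photons be sent
to a state of finite mean energy. The second holds for every gate which maps
the Schwartz space $\cS$ into itself, by the closed graph theorem. Examples
are $e^{iQ_1^3}$, $e^{i\cos Q_1}$ and $e^{if(N)}$ for arbitrary real $f$.
Neither condition is affected by adding modes on which $U$ acts trivially.

\begin{defn}
A {\sl word} in $U$ is a finite product of Gaussian gates and of the gates
$U^{\pm1}$. Its {\sl length} is the number of factors $U^{\pm1}$. The gate $U$
is {\sl universal} if its words are dense in the unitary group for the strong
operator topology.
\end{defn}

I show in \S3 that {\em every} non-Gaussian gate of finite energy is
universal. In \S4 I show that any two non-Gaussian gates of polynomial energy
simulate each other at polynomial cost. Gates of infinite energy are treated
in \S5, in the model which also allows measurement and feedforward; there the
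principle holds without exception.

The method resembles Gotay's proof that the torus has a full quantization
\cite{go}. He found a Heisenberg algebra inside the prequantization, and
showed that his unknown (an operator in the commutant) is invariant under the
metaplectic representation. That representation is multiplicity free, so
Schur's lemma left very few possibilities, and one further operator excluded
all but the desired one. My proof has three similar steps with a different unknown,
namely the space of all Hamiltonians which the words in $U$ can simulate. To
make this space usable I allow random words. This removes the need to prove
that any sum or commutator is self-adjoint.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Randomization}

Let $\cD$ be the linear span of the $e_\alpha$. For $L\ge1$ let $\cD_L$ be the
span of those with $|\alpha|\le L$, let $\Pi_L$ be the projector onto it, and
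put $m_L=\dim\cD_L\le(L+1)^n$. I write $\|T\|_L=\|T\Pi_L\|$.

Denote by $\cP_k$ the space of Weyl quantizations of real polynomials of
degree at most $k$. I use the following standard facts \cite[Chs.~2, 4]{fo}.
The elements of $\cP_2$ are essentially self-adjoint on $\cD$, and their
exponentials generate $\cG$. A gate $g$ is Gaussian iff $g^{-1}Rg=SR+y$ with
$S\in\mathrm{Sp}(2n,\R)$ and $y\in\R^{2n}$. Every pair $(S,y)$ occurs, and
determines $g$ up to a phase. Gaussian gates preserve $\cS$, and conjugation
by them acts on Weyl symbols through the corresponding affine maps.

In particular, for a gate $U$ of finite energy,
\begin{equation}\label{test}
U^{-1}R_jU\big|_{\cD}\in\cP_1\ \text{ for all } j
\quad\Longrightarrow\quad U\in\cG .
\end{equation}
Indeed, the self-adjoint operators $U^{-1}R_jU$ are then the closures of their
restrictions to $\cD$, and the commutation relations force the resulting
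affine map to be symplectic.

By an {\sl average} of a set of gates I mean an element of its convex hull,
closed in the weak operator topology. Averages are contractions. A product of
averages is an average of the corresponding products, since multiplication is
separately weakly continuous. One useful average is
\begin{equation}\label{twirl}
F^\natural=(2\pi)^{-n}\int_{[0,2\pi]^n}
e^{i\sum\theta_jN_j}\,F\,e^{-i\sum\theta_jN_j}\,d\theta ,
\end{equation}
the diagonal part of $F$ in the Hermite basis. The next lemma, a form of
Milman's theorem on extreme points, says that the randomness can always be
removed at the end.

\begin{lem}\label{milman}
Let $F$ be an average of a set $K$ of gates, and let $V$ be a gate with
$\|F-V\|_L<\varepsilon$. Then $\|W-V\|_L^2<2m_L\varepsilon$ for some $W\in K$.
In particular, if $K$ is closed in the unitary group, it contains all of its
unitary averages.
\end{lem}

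\begin{proof}
The function
$\Phi(T)=2\sum_{|\alpha|\le L}\re\langle Ve_\alpha,(V-T)e_\alpha\rangle$ is
affine and weakly continuous, and $\Phi(F)<2m_L\varepsilon$. So
$\Phi(W)<2m_L\varepsilon$ for some $W\in K$. As $W$ is unitary,
$\Phi(W)=\sum_{|\alpha|\le L}\|(W-V)e_\alpha\|^2$.
\end{proof}

I need two more remarks. First, if the $F_i$ are contractions and the $V_i$
are gates which preserve $\cD_L$, then
\begin{equation}\label{tele}
\|F_1\cdots F_r-V_1\cdots V_r\|_L\le\sum_i\|F_i-V_i\|_L .
\end{equation}
Second, let $V$ be any gate and $l\le L$, and suppose that
$\eta=\|(1-\Pi_L)V\|_l<1$. Then
\begin{equation}\label{cut}
\|V-V'\|_l\le2\eta\quad\text{for some gate $V'$ which preserves $\cD_L$.}
\end{equation}
For the singular values of $\Pi_LV:\cD_l\to\cD_L$ lie in $[1-\eta,1]$, and one
may take for $V'$ a suitable unitary extension of the isometric part of this
map.

Call $e^{iq(N_1,\dots,N_n)}$ a {\sl Kerr gate} if $q$ is a real polynomial of
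degree at most two. These gates can address one transition at a time, a
familiar device in quantum control \cite{bccs,ke}. I need it with bounds.

\begin{prop}\label{kerr}
Let $V$ be a gate which preserves $\cD_L$, and let $0<\varepsilon<1$. There
are an integer $M\le C(L/\varepsilon)^C$, with $C$ depending only on $n$, and
a finite convex combination $F$ of products of Gaussian gates and at most $M$
Kerr gates, such that $\|F-V\|_L<\varepsilon$. The estimate persists if each
Kerr gate $D$ is replaced by a contraction $D'$ with
$\|D'-D\|_{L+1}\le M^{-2}$.
\end{prop}

\begin{proof}
Fix a mode $j$, an angle $\theta$ and an index $\beta$ with $|\beta|<L$. Write
$\alpha^+$ for $\alpha$ with its $j$th entry raised by one. Put
$q_k=N_jN_k$ for $k\ne j$ and $q_j=N_j(N_j-1)/2$. Then
$q_k(\alpha^+)-q_k(\alpha)=\alpha_k$, so the Kerr gates
$D_t=e^{i\sum t_kq_k}$ satisfy
\[
D_t\,a_j^*\,D_t^{-1}e_\alpha=e^{it\cdot\alpha}a_j^*e_\alpha .
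\]
Let $Y_t=e^{i(\theta-t\cdot\beta)}a_j^*+e^{-i(\theta-t\cdot\beta)}a_j\in\cP_1$,
and let $t$ range over $\frac{2\pi}{L+1}\{0,\dots,L\}^n$. On $\cD_L$ the mean
of the operators $D_tY_tD_t^{-1}$ is
\[
X=\sqrt{\beta_j+1}\,\Big(e^{i\theta}|e_{\beta^+}\rangle\langle e_\beta|
+e^{-i\theta}|e_\beta\rangle\langle e_{\beta^+}|\Big).
\]
Let $F(\tau)$ be the mean of the gates $D_te^{i\tau Y_t}D_t^{-1}$. Since
$\|Y_t^2\|_L\le CL$ and $\|X\|^2\le L$, Taylor's formula gives
$\|F(\tau)-e^{i\tau X}\|_L\le CL\tau^2$. If the gates $D_t^{\pm1}$ are
replaced by contractions which are within $\eta$ of them on $\cD_{L+1}$, the
bound becomes $CL(\tau^2+\eta)$ for $|\tau|\le\pi$, because
$(1+i\tau Y_t)D_t^{-1}$ maps $\cD_L$ into $\cD_{L+1}$. By \eqref{tele},
\[
\|F(s/r)^r-e^{isX}\|_L\le CL/r\qquad(|s|\le\pi,\ \eta\le r^{-2}).
\]

Every element of $\mathrm{SU}(2)$ on the span of $e_\beta$ and $e_{\beta^+}$
is a product of three such rotations $e^{isX}$. The pairs $\{\beta,\beta^+\}$
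are the edges of a connected graph with $m_L$ vertices. Choose a spanning tree
and a leaf. One element of $\mathrm{SU}(2)$ for each edge suffices to carry a
given unit vector to the basis vector at the leaf, which can then be deleted.
Thus, up to a phase, $V$ agrees on $\cD_L$ with a product of $3m_L^2$
rotations. Choose $r$ with $3m_L^2CL/r<\varepsilon$, take $M=6m_L^2r$, and use
\eqref{tele} again.
\end{proof}

By \eqref{cut} and Lemma~\ref{milman}, a closed group which contains the
Gaussian gates and the Kerr gates is therefore the whole unitary group.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Universality Theorem}

I regard a Hamiltonian merely as a Hermitian matrix in the Hermite basis, with
no growth condition, and give the space of matrices the topology of entrywise
convergence. A polynomial $Y$ has finitely many nonzero entries in each row
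and column. Hence $X\mapsto i[Y,X]$ is defined and continuous on this space.

The dual space consists of the matrices with finitely many nonzero entries,
and can be realized inside the prequantum Hilbert space $L^2(\R^{2n})$. There
left and right multiplication by $\cP_1$ become two commuting Heisenberg
algebras, as in \cite[\S4]{go}, which differ by multiplication by the
coordinates. Combined with Schur's lemma, this leaves very few invariant
subspaces.

\begin{prop}\label{schur}
Let $\mathfrak k\neq0$ be a closed real subspace of the Hermitian matrices,
and suppose that $i[Y,\mathfrak k]\subset\mathfrak k$ for all $Y\in\cP_2$.
Then either $\mathfrak k=\cP_k$ for some $k$, or $\mathfrak k$ contains every
Hermitian matrix.
\end{prop}

\begin{proof}
For a finite matrix $T$ and $z\in\R^{2n}$, write
\[
\tr\big(Te^{iz\cdot R}\big)=p_T(z)\,e^{-|z|^2/4}.
\]
Put $\zeta_j=(z_j+iz_{n+j})/\sqrt2$. Then
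$e^{iz\cdot R}=e^{-|z|^2/4}e^{i\zeta\cdot a^*}e^{i\bar\zeta\cdot a}$ on $\cD$.
So if $T=|e_\beta\rangle\langle e_\alpha|$, then $p_T$ is a nonzero multiple
of $\zeta^\alpha\bar\zeta^\beta$ plus a polynomial of lower degree. Thus
$T\mapsto p_T$ is a linear bijection onto $\mathbb C[z]$.

Let $\mathcal I$ be the set of those $p_T$ for which $\tr(TX)=0$ for all
$X\in\mathfrak k$. By the Hahn--Banach theorem $\mathcal I$ determines
$\mathfrak k$. The annihilator of $\mathfrak k$ is stable under
$T\mapsto[T,Y]$ for $Y\in\cP_2$, and
\[
\tr\big([T,Y]e^{iz\cdot R}\big)=\tr\big(T[Y,e^{iz\cdot R}]\big).
\]
If $Y$ is linear, then $[Y,e^{iz\cdot R}]=\ell(z)e^{iz\cdot R}$ for a linear
form $\ell$, and these forms span all linear forms. Hence $\mathcal I$ is an
ideal. If $Y$ has a homogeneous quadratic symbol, then
$i[Y,e^{iz\cdot R}]=\xi e^{iz\cdot R}$, where $\xi$ is a linear Hamiltonian
vector field in $z$, and every such field occurs. Hence $\mathcal I$ is stable
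under
\[
p\mapsto\xi p-p\,\xi\big(|z|^2/4\big),
\]
and so, being an ideal, under $p\mapsto\xi p$.

Now the spaces of homogeneous polynomials of degrees $0,1,2,\dots$ are
irreducible and mutually inequivalent representations of
$\mathrm{sp}(2n,\R)$. By Schur's lemma $\mathcal I$ is a sum of some of them.
An ideal of this form is either zero, or consists of all polynomials which
vanish to some order $k+1$ at the origin. In the first case $\mathfrak k$
contains every Hermitian matrix. In the second $\mathfrak k=\cP_k$, because
the derivatives of $\tr(Te^{iz\cdot R})$ at $z=0$ are, up to powers of $i$,
the traces of $T$ against the Weyl-ordered monomials.
\end{proof}

It remains to attach such a space to a group.

\begin{prop}\label{flow}
Let $A$ be a self-adjoint operator whose domain contains $\cD$, and suppose
that $A|_{\cD}\notin\cP_3$. Then a closed group $K$ of gates which contains
$\cG$ and all $e^{itA}$ is the whole unitary group.
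\end{prop}

\begin{proof}
Let $\cC$ be the set of averages of $K$. It is convex and is stable under
products and adjoints. Say that a Hermitian matrix $X$ is {\sl tangent} if
there are $\kappa\in(0,1]$ and elements $F(\tau)\in\cC$ such that
\begin{equation}\label{tangent}
F(\tau)=1+i\tau X+O(\tau^{1+\kappa})\qquad(\tau\downarrow0).
\end{equation}
This is meant entrywise: the implied constant may depend on the entry, but
$\kappa$ may not. Rescaling $\tau$, taking adjoints and taking midpoints shows
that the tangent matrices form a real vector space. It contains $A$, since the
spectral theorem and the Cauchy--Schwarz inequality give
\begin{equation}\label{second}
\big|\langle\phi,(e^{i\tau A}-1-i\tau A)\psi\rangle\big|
\le\tfrac12\tau^2\|A\phi\|\,\|A\psi\|
\end{equation}
for $\phi$ and $\psi$ in the domain of $A$.

Next let $X$ be tangent and $Y\in\cP_2$. Put $s=\tau^{\kappa/2}$ and
$g=e^{isY}$, and fix an integer $r\ge4/\kappa$. For $\psi\in\cD$,
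\[
g^{-1}\psi=\sum_{l<r}\frac{(-isY)^l}{l!}\,\psi+O(\tau^2)
\]
in norm, and each $Y^l\psi$ lies in $\cD$. Insert this on both sides of
$F(\tau)-1$, an operator of norm at most two. By \eqref{tangent} the result is
\[
g\big(F(\tau)-1\big)g^{-1}=i\tau X+i\tau s\cdot i[Y,X]+O(\tau^{1+\kappa}).
\]
Consequently, with $\sigma=\frac12\tau^{1+\kappa/2}$,
\[
\tfrac12\big(gF(\tau)g^{-1}+F(\tau)^*\big)
=1+i\sigma\cdot i[Y,X]+O\big(\sigma^{(2+2\kappa)/(2+\kappa)}\big).
\]
The left side lies in $\cC$, so $i[Y,X]$ is tangent.

Proposition~\ref{schur} now applies to the closure $\mathfrak k$ of the space
of tangent matrices. The presence of $A$ excludes $\cP_0,\dots,\cP_3$.
Therefore $\mathfrak k\supset\cP_4$.

Finally, write $X^\natural$ for the diagonal part of a matrix $X$. If $X$ is
tangent, the operators $(F(1/m)^\natural)^m$ are diagonal contractions, and
they lie in $\cC$ by \eqref{twirl}. Their entries converge to those of the
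gate $e^{iX^\natural}$, so they converge strongly. Lemma~\ref{milman} then
gives $e^{iX^\natural}\in K$. Since $X\mapsto e^{iX^\natural}$ is strongly
continuous, the same is true for every $X\in\mathfrak k$. But the generator of
a Kerr gate is a diagonal element of $\cP_4$. Thus $K$ contains all Kerr
gates, which by \S2 suffices.
\end{proof}

\begin{thm}[Universality Theorem]\label{main}
Every non-Gaussian gate of finite energy is universal.
\end{thm}

\begin{proof}
Let $U$ be such a gate, and let $K$ be the closure of its words in the unitary
group. For each $Y\in\cP_2$, the group $K$ contains the flow of $A=U^{-1}YU$.
So it is enough to choose $Y$ in such a way that Proposition~\ref{flow}
applies.

Because $U$ has finite energy, $\cD$ lies in the domain of each
$A_j=U^{-1}R_jU$. If some $A_j|_{\cD}$ is not a polynomial, take $Y=R_j$.
Otherwise, by \eqref{test}, some $A_j|_{\cD}$ is a polynomial of degree
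$k\ge2$. Then $A_j$ preserves $\cD$, so $A_j^2$ is defined on $\cD$, and is
there a polynomial of degree $2k\ge4$. Take $Y=R_j^2$.
\end{proof}

The original assertion of \cite{lb} concerns Hamiltonians. It is contained in
the following corollary, which applies to every self-adjoint extension of
every polynomial of degree greater than two.

\begin{cor}
Let $H$ be a self-adjoint operator whose domain contains $\cD$. Then $\cG$ and
the gates $e^{itH}$ generate a dense subgroup of the unitary group iff
$H|_{\cD}\notin\cP_2$.
\end{cor}

\begin{proof}
If $H|_{\cD}\in\cP_2$ the group generated is $\cG$. This is not dense, since
it carries $e_0$ only to states with nonnegative Wigner function. In view of
Proposition~\ref{flow}, the remaining case is that $H$ agrees on $\cD$, and
hence on $\cS$, with a polynomial of degree three. After a Gaussian
conjugation its coefficient $c$ of $Q_1^3$ is nonzero. Let $g_s\in\cG$
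implement $(Q_1,P_1)\mapsto(sQ_1,P_1/s)$. As $s\to\infty$, the operators
$s^{-3}g_s^{-1}Hg_s$ tend to $cQ_1^3$ on $\cS$, which is a core for the limit.
Hence their flows converge strongly \cite[Thms.~VIII.21, VIII.25]{rs}. So the
closure of the group contains $e^{iQ_1^3}$, and Theorem~\ref{main} applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The Cost of Approximation}

The use of the Hahn--Banach theorem in \S3 hides the length of the words. When
the energy is polynomial it can be replaced by a division on the Fourier side,
in the manner of Werner's Tauberian theorem for operators \cite{we}.

\begin{thm}\label{cost}
Let $U$ be a non-Gaussian gate of polynomial energy. There is a constant $C$
with the following property. For all $L\ge1$ and $0<\varepsilon<1$, and every
gate $V$ which preserves $\cD_L$, some word $W$ in $U$ of length at most
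$C(L/\varepsilon)^C$ satisfies $\|W-V\|_L<\varepsilon$.
\end{thm}

\begin{proof}
Constants below depend only on $U$. By Proposition~\ref{kerr} and
Lemma~\ref{milman}, it suffices to approximate a Kerr gate $e^{iq}$, to within
$\varepsilon$ on $\cD_L$, by an average of words of length at most
$C(L/\varepsilon)^C$. The coefficients of $q$ may be reduced modulo $2\pi$.
Moreover $q=X+q_1$, where $X$ has a homogeneous quartic Weyl symbol and $q_1$
is affine in the $N_j$. So $X$ is diagonal and $e^{iq_1}$ is Gaussian, and it
is enough to approximate $e^{iX}$.

Take $A=U^{-1}YU$ as in the proof of Theorem~\ref{main}. As $U$ has polynomial
energy, $\|Ae_\alpha\|$ grows polynomially. Since $A$ is closed, it is
therefore defined on $\cS$, and for some integer $k$
\begin{equation}\label{temp}
\|A\psi\|\le C\|(1+N)^k\psi\|,\qquad\psi\in\cS .
\end{equation}
I claim that for each small $\rho>0$ there are a real measure $\mu$ on $\cG$
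modulo phases and a real number $c$ such that, whenever $|\alpha|\le L$,
\begin{gather}
f_\alpha:=\int\langle ge_\alpha,Age_\alpha\rangle\,d\mu(g)
=\langle e_\alpha,Xe_\alpha\rangle+c+O(\rho L^3),\label{mu1}\\
\int\big(1+\|Age_\alpha\|^2\big)\,d|\mu|(g)\le C(L/\rho)^C.\label{mu2}
\end{gather}

Suppose first that $A|_{\cD}$ is a polynomial. Its Gaussian conjugates span a
finite-dimensional space, which contains $\cP_4$ by Proposition~\ref{schur}.
So $X$ is a linear combination, with bounded coefficients, of a fixed finite
set of conjugates of $A$. This proves the claim in this case.

Now suppose that $A|_{\cD}$ is not a polynomial. For $\psi\in\cS$ put
$\chi_\psi(z)=\langle\psi,e^{iz\cdot R}\psi\rangle$. By \eqref{temp} and the
kernel theorem there is a tempered distribution $u$ on $\R^{2n}$ such that
$\langle\psi,A\psi\rangle=u(\chi_\psi)$. It is not supported at the origin,
since $A|_{\cD}$ would then be a polynomial. Let $g=g_{S,y}$ satisfy
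$g^{-1}Rg=S(R+y)$. Then
\[
\langle g\psi,Ag\psi\rangle=u_S\big(e^{iz\cdot y}\chi_\psi\big),
\]
where $u_S$ is the image of $u$ under $z\mapsto S^{t}z$.

For a test function $\omega$ on $\mathrm{Sp}(2n,\R)$ set
$v=\int u_S\,\omega(S)\,dS$. The group acts transitively on
$\R^{2n}\setminus\{0\}$, so on that set this averaging operator has a smooth,
properly supported kernel. Thus $v$ is a smooth function away from the origin.
As $\omega$ tends to the unit mass at the identity, $v$ tends to $u$. Hence
one can fix $\omega$ and $z_0\ne0$ with $v(z_0)\neq0$.

Let $\varphi(z)=\delta^{-2n}\varphi_0((z-z_0)/\delta)$, where $\varphi_0\ge0$
is a test function of integral one and $\delta$ is small. Write
$\varphi(z)/v(z)=\int h(y)e^{iz\cdot y}\,dy$. For every $l$,
\begin{equation}\label{moments}
\int(1+|y|)^l\,|h(y)|\,dy\le C_l\,\delta^{-2n-l}.
\end{equation}
For a unit vector $\psi\in\cS$,
\begin{align*}
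\iint\langle g_{S,y}\psi,Ag_{S,y}\psi\rangle\,h(y)\,\omega(S)\,dy\,dS
&=\int\varphi\,\chi_\psi\,dz\\
&=\chi_\psi(z_0)+O\big(\delta\|(1+N)^{1/2}\psi\|\big).
\end{align*}
The expectations of $A$ are real. So the real part of the measure
$h\omega\,dy\,dS$ yields $\langle\psi,\cos(z_0\cdot R)\psi\rangle$, with the
same error.

Fix $w\in\R^{2n}\setminus\{0\}$. There is a Gaussian gate $g_\rho$, with $y=0$
and $\|S\|\le C/\rho$, for which
$g_\rho^{-1}(z_0\cdot R)g_\rho=\rho\,w\cdot R$: carry $z_0\cdot R$ to $Q_1$,
dilate, and carry $Q_1$ to $w\cdot R$. Taking $\psi=g_\rho e_\alpha$ and
$\delta=\rho^6$, one obtains
$\langle e_\alpha,\cos(\rho\,w\cdot R)e_\alpha\rangle$ with error
$O(\rho^5L^{1/2})$. The same can be done for $\cos(2\rho\,w\cdot R)$. But for
all real $t$,
\[
\rho^{-4}\big(2\cos2\rho t-8\cos\rho t+6\big)=t^4+O(\rho^2t^6).
\]
This gives \eqref{mu1} with $(w\cdot R)^4$ in place of $X$. The gates in the
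support of the measure are of the form $g=g_{S,y}g_\rho$ or
$g_{S,y}g_{2\rho}$, with $S$ in a fixed compact set. For these \eqref{temp}
yields $\|Age_\alpha\|\le C\rho^{-2k}(1+|y|)^{2k}L^k$, so \eqref{mu2} follows
from \eqref{moments}. Since a fixed finite set of fourth powers spans the
homogeneous quartics, the claim is proved.

If $\mu=0$, put $F(\tau)=1$. Otherwise let $b$ be the total mass of $|\mu|$,
write $d\mu=\epsilon(g)\,d|\mu|$ with $\epsilon=\pm1$, and put
\[
F(\tau)=b^{-1}\int g^{-1}e^{i\tau b\,\epsilon(g)A}g\;d|\mu|(g).
\]
This is an average of words of length two. By \eqref{second}, \eqref{mu2} and
the Cauchy--Schwarz inequality,
\[
\big|\langle e_\alpha,F(\tau)e_\alpha\rangle-e^{i\tau f_\alpha}\big|
\le C\tau^2(L/\rho)^C\qquad(|\alpha|\le L).
\]
Together with \eqref{mu1}, this shows that
\[
\big\|e^{-ic}\big(F(1/m)^\natural\big)^m-e^{iX}\big\|_L
\le C\rho L^3+C(L/\rho)^C/m .
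\]
The first operator on the left is an average of words of length at most $2m$.
Take $\rho$ to be a small multiple of $\varepsilon/L^3$, and then $m$ to be a
large multiple of $(L/\rho)^C/\varepsilon$.
\end{proof}

\begin{cor}\label{indep}
Let $U$ and $V$ be gates of polynomial energy on $n$ modes, with $U$
non-Gaussian. Consider a circuit on any number of modes, consisting of
Gaussian gates and of $T\ge1$ applications of $V$. Suppose that, for a given
input, the mean photon number never exceeds $E\ge1$. Then for
$0<\varepsilon<1$ its output is reproduced to within $\varepsilon$ in norm by
a circuit of Gaussian gates and at most $C(TE/\varepsilon)^C$ applications of
$U^{\pm1}$. The constant $C$ depends only on $U$ and $V$.
\end{cor}

\begin{proof}
One has $\|(1-\Pi_L)V\|_l\le Cl^CL^{-1/2}$. So by \eqref{cut} and
Theorem~\ref{cost} there is, for $0<\eta<1$, a word $W$ of length at most
$C(l/\eta)^C$ with $\|W-V\|_l<\eta$. On a state of mean photon number at most
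$E$, whether or not it is entangled with other modes, $W$ and $V$ then differ
by at most $\eta+2(E/l)^{1/2}$. Replace each $V$ by $W$ and add these errors
along the original circuit. It suffices to take $\eta=\varepsilon/2T$ and
$l=\lceil16ET^2/\varepsilon^2\rceil$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Gates of Infinite Energy}

In practice Gaussian gates are supplemented by measurements of position. In
that model the condition on the energy can be dropped, and $U^{-1}$ is not
needed.

A pure state is {\sl Gaussian} if its wave function is the exponential of a
quadratic polynomial or, equivalently, if it lies in the $\cG$-orbit of $e_0$.
A {\sl protocol} with resource $\phi$ is a finite sequence of steps of four
kinds:
\begin{enumerate}
\item[({\em i\/})] adjoining modes in a Gaussian state or in the state $\phi$;
\item[({\em ii\/})] measuring the position of a mode;
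\item[({\em iii\/})] applying a Gaussian gate, which may depend measurably on
earlier outcomes;
\item[({\em iv\/})] discarding modes.
\end{enumerate}
Averaging over the outcomes, a protocol defines a channel. A gate $V$ is
{\sl realizable} from $\phi$ if some sequence of such channels converges to
$\varrho\mapsto V\varrho V^*$, in trace norm on every state $\varrho$.
Channels contract the trace norm, so the realizable gates are closed under
products and under strong limits in the unitary group.

\begin{thm}\label{adapt}
Every gate is realizable from any one non-Gaussian pure state $\phi$ of
finitely many modes. Moreover, every non-Gaussian gate $U$ produces such a
state when it is applied to part of a suitable Gaussian state.
\end{thm}

The proof combines Theorem~\ref{main} with three known devices: the
multiplication of wave functions by measurement \cite{vsg}, Hudson's argument
about zeros \cite{hu}, and the teleportation of the cubic gate \cite{gkp}.

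\begin{proof}
Let $\cR$ be the set of nonzero wave functions, in any number of variables,
whose normalized states can be prepared by protocols to arbitrary accuracy. It
is stable under Gaussian gates, tensor products and nonzero $L^2$ limits.

Suppose that $\Psi(x,t)$ lies in $\cR$, that $t\mapsto\Psi(\cdot,t)$ is
continuous into $L^2$, and that $\Psi(\cdot,0)\ne0$. Then
$\Psi(\cdot,0)\in\cR$. For one may measure $t$ and accept the outcome when it
lies in a small ball about $0$. This happens with positive probability. So
among sufficiently many independent trials one succeeds with probability close
to one, and a permutation of the modes moves it to the output.

Apply this to $\Psi(x,t)=\psi(x)\gamma(x+t)$. It shows that if
$\psi,\gamma\in\cR$ and $\gamma\in\cS$, then $\psi\gamma\in\cR$ unless it is
zero. Since the Fourier transform is a Gaussian gate, $\cR$ is also stable
under convolution with Gaussians.

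Now consider the entire function
\[
\Theta(z)=\int\phi(y)\,e^{-(z-y)\cdot(z-y)}\,dy,\qquad|\Theta(z)|\le Ce^{|z|^2}.
\]
If it had no zeros, its logarithm would be a polynomial of degree at most two.
Taking Fourier transforms on the real domain would then show that $\phi$ is
Gaussian. So $\Theta$ has a zero. Translating and modulating $\phi$ moves the
zeros in the real and imaginary directions respectively, so I may assume that
$\Theta(0)=0$. The Schwartz function $e^{-|x|^2}\Theta(x)$ lies in $\cR$.
Restrict it to a real line through $0$ on which it does not vanish
identically. This gives a Schwartz function $f\in\cR$ of one variable with a
zero of finite order $k\ge1$ at the origin.

As $\delta\to0$, the functions $\delta^{-k}f(\delta x)e^{-x^2}$ tend to a
nonzero multiple of $x^ke^{-x^2}$, which thus lies in $\cR$. Multiply its
Fourier transform by the Gaussian $e^{b\xi-\delta\xi^2}$, where
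$b=\sqrt{k/2}$, and again let $\delta\to0$. The result is
$(x-ib)^ke^{-(x-ib)^2}$. After a dilation and a modulation one finds that
\[
h(x)=\big((1+ix)\,e^{-ix-x^2/2}\big)^k\in\cR .
\]
Here $|h|\le1$, and $\log h(x)=-ikx^3/3+O(x^4)$ near $0$. Therefore
$h(m^{-1/3}x)^m$ tends boundedly to $e^{-ikx^3/3}$ as $m\to\infty$. After
rescaling, $e^{ix^3}\gamma(x)\in\cR$ for every Gaussian $\gamma$.

Let $\psi(x)$ be an input, which may depend on further variables. Adjoin the
state just found, with $\|\gamma\|=1$, and change variables to obtain
$\psi(x)e^{i(x+t)^3}\gamma(x+t)$. Measure $t$ and apply the Gaussian gate
$e^{-i(3x^2t+3xt^2+t^3)}$. The averaged output is the partial trace over $t$
of the state $e^{ix^3}\psi(x)\gamma(x+t)$. Its distance from the product
$e^{ix^3}\psi(x)\gamma(t)$ tends to zero as $\gamma$ is dilated. So
$e^{iQ_1^3}$ is realizable, as is its inverse, which is conjugate to it under
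reflection. By Theorem~\ref{main} every gate is realizable.

For the second assertion, let $\phi(x,y)$ be the integral kernel of
$B=Ue^{-N}$. It is obtained by applying $U$, in the variable $x$, to the
Gaussian kernel of $e^{-N}$. Suppose that $\phi=e^{p}$ with $p$ a quadratic
polynomial. Then $U\cD=B\cD\subset\cS$. Also $\phi$ is annihilated by the $2n$
independent operators $\partial_i-\partial_ip$. These provide a
$2n$-dimensional space of pairs $(\ell',\ell)$ with $\ell'B=B\ell$ on $\cD$,
where $\ell'$ is complex linear in $R$ and $\ell$ is complex affine in $R$.
Since $B$ is injective, $\ell'=0$ implies $\ell=0$. Hence every $\ell'$
occurs, and in particular $R_jB=B\ell_j$ for some $\ell_j$. But then
$U^{-1}R_jU=e^{-N}\ell_je^{N}$ on $\cD$. This is affine in $R$ and symmetric,
so $U$ is Gaussian by \eqref{test}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

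\section{Discussion}

Universality is much stronger than irreducibility, and the quantization of the
torus in \cite{go} illustrates the difference. The Weil--Brezin--Zak transform
\[
(Z\psi)(x,y)=\sum_{k\in\mathbb Z}\psi(x+k)\,e^{-2\pi iky}
\]
identifies $L^2(\R)$ with the square integrable sections of the prequantum
bundle over $T^2$. The Heisenberg group and the flows of the prequantum
operators act by unitary bundle maps which cover area-preserving
diffeomorphisms. The group they generate is irreducible, and contains many
non-Gaussian gates of polynomial energy. Yet it preserves
$\int_{T^2}|Z\psi|$, a continuous nonconstant function on the unit sphere, and
so is not dense. Thus $\cG$ cannot be replaced by the Heisenberg group in
Theorem~\ref{main}. As in \cite{go}, the Heisenberg algebra sets up the
problem and the metaplectic representation decides it.

A second point is the relation to the Groenewold--Van Hove theorem. Behind
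that theorem, and behind the argument of \cite{lb}, lies the fact that the
quadratic polynomials form a maximal Lie subalgebra of all polynomials.
Theorem~\ref{main} is a counterpart for groups: a proper closed group
containing $\cG$ has no non-Gaussian elements of finite energy. I have not
proved that $\cG$ is a maximal closed subgroup outright, and
Theorem~\ref{adapt} does not imply it, since it uses measurements. The
difficulty is that when $e_\alpha$ is outside the domain of $A$, the real part
of $1-\langle e_\alpha,e^{i\tau A}e_\alpha\rangle$ may dominate its imaginary
part. Random words then tend to contractions which are not unitary. Is there a
non-Gaussian gate, necessarily of infinite energy, which is not universal?

Finally, the cost in Theorem~\ref{cost} is polynomial in $1/\varepsilon$. This
is enough to transfer computations of polynomial size and energy from one gate
to another, as in Corollary~\ref{indep}, although I make no claim about the
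mean energy inside the new circuit. In finite dimensions the Solovay--Kitaev
theorem gives a cost polynomial in $\log(1/\varepsilon)$. I do not know for
which gates $U$ that stronger bound holds.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
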